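\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Reinforced walks and the Gaussian free field]{Reinforced random walks,
the supersymmetric hyperbolic sigma model and the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
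Edge-reinforced random walk (ERRW) and the vertex-reinforced jump process
(VRJP) are random walks in an explicit random environment, identified by Sabot
and Tarr\`es with the supersymmetric hyperbolic sigma model. We determine the
large-scale fluctuations of this environment on $\Z^d$, $d\ge3$, at weak
reinforcement. The mixing field converges to the Gaussian free field, both in
the whole space and in boxes, and so do the logarithms of the
Coppersmith--Diaconis weights of ERRW. The two bosonic fields of the sigma model
converge to independent free fields with the same stiffness. Its two-point
function is asymptotic to a multiple of $|x|^{2-d}$, which turns the
quasi-diffusive bounds of Disertori, Spencer and Zirnbauer into an exact
diffusive law. The proof represents every linear statistic of the environment as
a Brownian motion stopped at an electrical energy.
\end{abstract}
\maketitle

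\section{Introduction}

Let $d\ge3$, and consider $\Z^d$ with its nonoriented nearest-neighbour edges.
The Edge Reinforced Random Walk (ERRW) with initial weight $a>0$ leaves its
current position along an edge chosen with probability proportional to $a$ plus
the number of earlier crossings of that edge \cite{cd}. Given positive weights
$(W_e)$, the Vertex-Reinforced Jump Process (VRJP) jumps from $x$ to a neighbour
$y$ at rate $W_{xy}(1+\text{time already spent at }y)$ \cite{dv}.

Sabot and Tarr\`es \cite{st} showed that ERRW is the jump chain of a VRJP with
independent Gamma$(a,1)$ weights. They also showed that, on a finite graph, the
jump chain of VRJP is a mixture of reversible Markov chains with conductances
$W_{xy}e^{t_x+t_y}$. The \emph{mixing field} $t$ has an explicit density whose
normalizing constant does not depend on $W$. This density is a marginal of the
supersymmetric hyperbolic sigma model \cite{z,dsz}.

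Both walks are recurrent at strong reinforcement \cite{ds,st,ack} and transient
at weak reinforcement \cite{dsz,st,dst}, with a single transition in between
\cite{p}. Sabot and Zeng \cite{sz} constructed the mixing field in infinite
volume, and proved a functional central limit theorem for the walks at weak
reinforcement. The integrability of the field in the transient phase is studied
in \cite{blps}.

Less is known about the fluctuations of the field at large distances. In the
transient phase the sigma model breaks a continuous symmetry, and one expects two
bosonic Goldstone modes, that is, two massless free fields with a common
stiffness. Disertori, Spencer and Zirnbauer \cite{dsz} obtained upper and lower
bounds of diffusive type for the two-point function. These bounds do not match,
and they called the phase quasi-diffusive. To our knowledge, neither the scaling
limit nor the exact decay of correlations was known for any value of the
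parameters. The action of $t$ is nonlocal and not convex, so the theory of convex
gradient fields \cite{ns,gos} does not apply. For a purely fermionic relative of
the model, sharp asymptotics were obtained by renormalization in \cite{bch}.

We solve this problem at weak reinforcement, and more generally under a moment
condition on $e^t$. Our starting point is the idea of \cite{st}, that the
environment is an exactly normalized sigma model. In the coordinates of
\cite{stz,sz}, this normalization makes the conditional law of each new site a
Brownian first-passage law. In Section~\ref{s:bm}, Theorem~\ref{t:bm}, we deduce
that a linear statistic of $e^t$ is a Brownian motion stopped at the Green energy
of the test function. A central limit theorem for the field is thereby reduced to
a law of large numbers for an electrical network. Section~\ref{s:main} states the
main result, Theorem~\ref{t:main}, and Section~\ref{s:proof} proves it. In
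Section~\ref{s:errw} we apply it to the environment of ERRW, and in
Section~\ref{s:susy} to the sigma model.

\section{From the mixing field to a Brownian motion}\label{s:bm}

The weights $(W_e)$ are positive and i.i.d. The two cases of interest are a
constant $w$, for VRJP, and Gamma$(a,1)$ weights, for ERRW. We write $|x|$ for
the Euclidean norm, $\|x\|$ for the supremum norm, and
$\La_r(x)=\{y\in\Z^d:\|y-x\|\le r\}$, $\La_r=\La_r(0)$. For a random variable,
$\|\cdot\|_q$ is the $L^q$ norm. Constants $C$ may change from line to line.

Let $U\subset\Z^d$ be finite, and contract its complement to one vertex $\delta$.
By Theorem 2 and Section 6 of \cite{st}, the mixing field of VRJP started at
$\delta$ has the law
\begin{equation}\label{mu}
\mu_U^W(dt)=e^{-\sum_{x\in U}t_x}\,e^{-\Xi(W,t)}\sqrt{D(W,t)}
\prod_{x\in U}\frac{dt_x}{\sqrt{2\pi}} .
\end{equation}
Here $t=0$ outside $U$, $\Xi(W,t)=\sum_{\{x,y\}}W_{xy}(\cosh(t_x-t_y)-1)$, and
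$D(W,t)$ is the determinant of the Dirichlet Laplacian of $U$ with conductances
$W_{xy}e^{t_x+t_y}$.

We use the following facts from \cite{stz,sz}. Given $W$, there is a random field
$(\beta_x)_{x\in\Z^d}$ such that, for finitely supported $k\ge0$,
\begin{equation}\label{laplace}
\E\big(e^{-\ip{k,\beta}}\mid W\big)
=e^{-\sum_{\{x,y\}}W_{xy}(\sqrt{(1+k_x)(1+k_y)}-1)}\prod_x(1+k_x)^{-1/2}.
\end{equation}
Let $H=2\beta-W$, let $H_U$ be its restriction to $U\times U$, and put
$\eta^U_x=\sum_{y\notin U}W_{xy}$ for $x\in U$. Given $W$, the density of
$\beta_U$ is proportional to
\begin{equation}\label{nu}
\mathbf 1_{\{H_U>0\}}(\det H_U)^{-1/2}
\exp\Big(-\tfrac12\ip{1,H_U1}-\tfrac12\ip{\eta^U,H_U^{-1}\eta^U}\Big).
\end{equation}
Let $G^U=H_U^{-1}$, extended by $0$. Let $\psi^U=G^U\eta^U$ on $U$ and $\psi^U=1$
outside $U$, so that $H\psi^U=0$ on $U$. Then $t^U=\log\psi^U$ has the law
\eqref{mu}. Finally, the limits $\psi=\lim\psi^{\La_n}$ and $G=\lim G^{\La_n}$
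exist and are finite a.s., and $H\psi=0$. We set $\psi^{\Z^d}=\psi$,
$G^{\Z^d}=G$ and $\F_U=\sigma(W,\beta_U)$.

Call two sets \emph{separated} if no edge meets both. The variables $\psi^U$ and
$G^U$ depend only on $\beta_U$ and on the weights of the edges meeting $U$. By
\eqref{laplace}, these data are independent for separated sets.

\begin{theorem}\label{t:bm}
Let $U\subset V$, where $U$ is finite, possibly empty, and $V$ is finite or equal
to $\Z^d$. For finitely supported $\la:\Z^d\to\R$, put
\[
X=\ip{\la,\psi^V-\psi^U},\qquad Q=\ip{\la,(G^V-G^U)\la}.
\]
On an enlarged probability space there is a Brownian motion $B$, in a filtration
whose initial $\sigma$-field contains $\F_U$, such that $Q$ is a stopping time
and $X=B_Q$.
\end{theorem}

The martingale $\psi^U$ and its bracket $G^U$ were found in \cite{sz}, and the
link between $\beta$ and Brownian hitting times is due to \cite{sz2}.
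Theorem~\ref{t:bm} is a site-by-site form of these ideas.

\begin{proof}
Suppose first that $V=U\cup\{z\}$. Let $v=(W_{zx})_{x\in U}$, and define $f$ by
$f=G^Uv$ on $U$, $f(z)=1$ and $f=0$ outside $V$. Put
\[
\xi=2\beta_z-\ip{v,G^Uv},\qquad T=1/\xi,\qquad b=\ip{f,\eta^V}>0 .
\]
Both $f$ and $b$ are $\F_U$-measurable. The Schur complement formula gives
$\det H_V=\xi\det H_U$ and $G^V=G^U+T\,f\otimes f$. In particular
$\psi^V_z=bT$. The function $\psi^V-\psi^U$ is annihilated by $H$ on $U$ and
vanishes outside $V$, so it equals $(bT-1)f$.

By \eqref{nu} for $V$, the conditional density of $\xi$ given $\F_U$ is
proportional to $\xi^{-1/2}e^{-\xi/2-b^2/(2\xi)}$ on $(0,\infty)$. Hence $T$ has
the conditional density
\begin{equation}\label{ig}
(2\pi T^3)^{-1/2}\exp\big(-(1-bT)^2/(2T)\big).
\end{equation}
This is the law of the first time at which $B'_s+bs=1$, for a Brownian motion
$B'$ independent of $\F_U$. Realizing $T$ in this way, we have $bT-1=-B'_T$. With
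$\theta=\ip{\la,f}$, we obtain $X=-\theta B'_T$ and $Q=\theta^2T$. If
$\theta\ne0$, take $B_s=-\theta B'_{s/\theta^2}$. If $\theta=0$, then $X=Q=0$.

In general, add the sites of $V\setminus U$ one at a time, with independent
Brownian motions. When $V=\Z^d$, choose an order that passes through $\La_n$ for
all large $n$. Run the resulting Brownian pieces one after the other, and continue
with an independent Brownian motion after the total time, which is $Q$.
\end{proof}

The Burkholder--Davis--Gundy inequality and optional stopping give, for $q\ge1$
and whenever $\E Q<\infty$,
\begin{equation}\label{bdg}
\|X\|_{2q}\le C_q\|Q\|_q^{1/2},\qquad \E(X\mid\F_U)=0,\qquad
\E(X^2\mid\F_U)=\E(Q\mid\F_U).
\end{equation}

Our only hypothesis will be the moment condition
\begin{equation}\tag{$M_p$}
\E(W_e^p+W_e^{-p})<\infty,\qquad
\sup_{U\text{ finite}}\ \sup_x\ \E\big((\psi^U_x)^p+(\psi^U_x)^{-p}\big)<\infty .
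\end{equation}
Bounds of this kind were first obtained by multiscale analysis in \cite{dsz,dst}.
We include a direct proof of the version we need.

\begin{proposition}\label{p:mom}
For every $p$, condition $(M_p)$ holds for constant weights $w\ge w_0(d,p)$ and
for Gamma$(a,1)$ weights with $a\ge a_0(d,p)$.
\end{proposition}

\begin{proof}
Fix an integer $q\ge p/2$ and a finite $U$, and assume $a>2q$ in the gamma case.
Put $m=\max_x\E(\psi^U_x+1/\psi^U_x)^{2q}$. We first check that $m$ is finite.
The measure \eqref{mu} has mass one for every multiple of $W$, and $D$ is
homogeneous of degree $|U|$ in $W$. It follows that $\Xi$ has the
Gamma$(|U|/2,1)$ law and is independent of $W$. Since
$e^{|t_y-t_z|}\le2+2\Xi/W_{yz}$ on each edge, multiplying along a simple path
from $x$ to $U^c$ gives $m<\infty$.

Let $x\in U$ and condition on $\F_{U\setminus\{x\}}$. By \eqref{ig},
$Y=\psi^U_x=bT$ is inverse Gaussian with mean $1$ and shape $b$. Thus
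$b(Y+1/Y-2)$ has the $\chi^2_1$ law, and $1/Y$ has mean $1+1/b$. The variable
$\rho=G^U(x,x)/Y^2=1/(bY)$ therefore has conditional mean at least $b^{-2}$. By
Jensen's inequality,
\begin{equation}\label{close}
\E(Y+1/Y)^{2q}\le C_q(1+\E b^{-2q})\le C_q(1+\E\rho^q).
\end{equation}

Since $H\psi^U=0$ on $U$, multiplying $H_U$ on both sides by the diagonal matrix
$\psi^U$ gives the Dirichlet Laplacian with conductances
$c^U_{yz}=W_{yz}\psi^U_y\psi^U_z$. So $\rho$ is the resistance from $x$ to $U^c$
in this network. Let $\theta$ be the unit current from $x$ to infinity in $\Z^d$
with unit conductances, and let $R_d=\sum_e\theta_e^2<\infty$. Thomson's principle
gives $\rho\le\sum_e\theta_e^2/c^U_e$, where the sum runs over the edges meeting
$U$. Hence $\E\rho^q\le R_d^q\max_e\E(c^U_e)^{-q}$.

For constant weights, $\E(c_e^U)^{-q}\le w^{-q}m$. For gamma weights, condition
on $t^U$ and on all weights but $W_{yz}$. By \eqref{mu}, the density of $W_{yz}$
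is then proportional to $W^{a-1}e^{-W\cosh(t_y-t_z)}$ times a nondecreasing
function of $W$. Dropping this function can only increase the mean of $W^{-q}$.
Since $e^{-t_y-t_z}\cosh(t_y-t_z)=\frac12(e^{-2t_y}+e^{-2t_z})$, we obtain
$\E(c_e^U)^{-q}\le m\,\Gamma(a-q)/\Gamma(a)$. In both cases \eqref{close} gives
$m\le C_q+m/2$ once $w$ or $a$ is large, uniformly in $U$.
\end{proof}

\section{The scaling limit of the mixing field}\label{s:main}

From now on we assume $(M_p)$, where $p=p(d)$ is a large constant. The proofs use
H\"older's inequality with finitely many exponents, all depending only on $d$,
and $p$ is chosen to accommodate them.

By \eqref{ig} we have $\E(bT\mid\F_U)=1$, so $\psi^U$ is a martingale along
increasing sequences of sets. It is bounded in $L^p$, whence
$\psi^U=\E(\psi\mid\F_U)$. In particular $\psi$ does not depend on the
exhaustion, and it is a translation covariant function of $(W,\beta)$. It is
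positive, has mean one, and satisfies $\E(\psi_0^p+\psi_0^{-p})<\infty$. The
infinite-volume mixing field is $t=t^{\Z^d}=\log\psi$.

The conductances
\[
c_{xy}=W_{xy}\psi_x\psi_y
\]
are stationary and ergodic, and their law is invariant under the symmetries of the
lattice. Both $c$ and $1/c$ lie in $L^{p/3}$. Let $g_V(x,y)$ be the mean time
spent at $y$ by the walk with jump rates $c$, started at $x$ and killed on leaving
$V$. Write $g=g_{\Z^d}$. Since $H\psi=0$,
\begin{equation}\label{doob}
G^V(x,y)=\psi_x\psi_y\,g_V(x,y).
\end{equation}

Let $\OO$ be either $\R^d$ or $(-1,1)^d$, and put
$U_L=\{x\in\Z^d:x/L\in\OO\}$. Let $\GG_\OO$ be the Dirichlet Green function of
$-\Delta$ in $\OO$. In the whole space we write
\[
\GG(x)=\GG_{\R^d}(0,x)=\frac{\Gamma(d/2-1)}{4\pi^{d/2}}\,|x|^{2-d}.
\]
The Gaussian free field on $\OO$ is the centred Gaussian field $h$ with
\[
\E\ip{h,\varphi}^2=\iint\varphi(u)\GG_\OO(u,v)\varphi(v)\,du\,dv .
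\]

\begin{proposition}\label{p:green}
i) The variable $S_x(r)=\sup_{\|y-x\|\ge r}g(x,y)$ satisfies
$\|S_x(r)\|_{64}\le C(1+r)^{2-d}$.

\noindent ii) There is $\sigma\in(0,\infty)$, independent of $\OO$, with the
following property. For every compact $\CC\subset\OO$ and every $\eps>0$,
\[
\big\|L^{d-2}g_{U_L}(x,y)-\sigma^{-1}\GG_\OO(x/L,y/L)\big\|_{32}
\longrightarrow0\qquad(L\to\infty),
\]
uniformly over $x,y\in L\CC$ with $|x-y|\ge\eps L$.
\end{proposition}

\begin{theorem}\label{t:main}
Let $d\ge3$ and assume $(M_p)$ with $p=p(d)$. This holds for VRJP with $w$ large
and for ERRW with $a$ large.

\noindent i) As $|x|\to\infty$,
\[
\Cov(t_0,t_x)\sim\Cov(e^{t_0},e^{t_x})\sim\sigma^{-1}\GG(x).
\]

\noindent ii) Let $\varphi$ be continuous with compact support in $\OO$, and put
$\la_x=L^{-(d+2)/2}\varphi(x/L)$. As $L\to\infty$, the two variables
\[
\sum_x\la_x\big(t^{U_L}_x-\E t_0\big)\qquad\text{and}\qquad
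\sum_x\la_x\big(e^{t^{U_L}_x}-1\big)
\]
converge in law to $\sigma^{-1/2}\ip{h,\varphi}$, and their difference tends to
$0$ in $L^2$.
\end{theorem}

\noindent N.B.: 1) By linearity, ii) holds jointly for finitely many test
functions. In the proof we allow $\varphi$ to be replaced by functions
$\varphi_L$ that converge uniformly to $\varphi$ and are supported in a fixed
compact set $\CC\subset\OO$.

\noindent 2) The constant $\sigma$ is the effective conductivity of $c$: the walk
with rates $c$ rescales to a Brownian motion with covariance $2\sigma I$. One
constant thus governs both the fluctuations of the environment and transport in
it.

\begin{remark}
Weak reinforcement is used only through $(M_p)$. We expect this condition to hold
throughout the transient phase, but we do not prove that here.
\end{remark}

\section{Proof of Proposition \ref{p:green} and Theorem \ref{t:main}}
\label{s:proof}

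\subsection{Proof of Proposition \ref{p:green} i)}

This subsection and the next adapt the classical arguments of De Giorgi and Moser.
Quenched estimates of the same type appear in \cite{ads2}; here we need them in
$L^q$. Harmonicity refers to the conductances $c$. We write
\[
\EE(u,v)=\sum_ec_e\nabla_eu\,\nabla_ev,\qquad \EE(u)=\EE(u,u),\qquad
c(y)=\sum_{z\sim y}c_{yz},
\]
and, for $r\ge1$,
\[
K(x,r)=r^{-d}\sum_{e\text{ meeting }\La_{9r}(x)}(c_e^{2d}+c_e^{-2d})\ \ge1 .
\]
By Minkowski's inequality, the moments of $K(x,r)$ that we use are bounded
uniformly in $x$ and $r$. Put $\eps_0=2^{-d-1}$.

\begin{lemma}\label{l:dg}
There are $\kappa,c_0>0$, depending only on $d$, with the following property. Let
$u$ be harmonic on $\La_{2r}(x)$, with $u\le1$ on $\La_{2r+1}(x)$. If $u>0$ at no
more than $c_0K(x,r)^{-\kappa}r^d$ points of $\La_{2r}(x)$, then $u\le\eps_0$ on
$\La_r(x)$.
\end{lemma}

\begin{proof}
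Write $K=K(x,r)$. For $j\ge0$, let $k_j=\eps_0(1-2^{-j})$, $r_j=r(1+2^{-j})$ and
\[
A_j=\{y\in\La_{r_j}(x):u(y)>k_j\},\qquad a_j=r^{-d}|A_j| .
\]
Let $v=(u-k_j)_+$. Choose $\zeta$ equal to $1$ on $\La_{r_{j+1}}(x)$ and to $0$
outside $\La_{r_j}(x)$, with $|\nabla\zeta|\le2^{j+1}/r$. We have the identity
\[
\EE(\zeta v)=\EE(v,\zeta^2v)+\sum_{\{y,z\}}c_{yz}v_yv_z(\zeta_y-\zeta_z)^2 .
\]
The first term on the right is nonpositive, since $v$ is subharmonic. Using
$v\le1$ and H\"older's inequality,
\[
\EE(\zeta v)\le C4^jr^{-2}\sum_{y\in A_j}c(y)
\le C4^jr^{d-2}K^{1/(2d)}a_j^{1-1/(2d)} .
\]
Let $s=4d/(2d+1)$ and $1/s^*=1/s-1/d$, so that $2/s^*=1-3/(2d)$. The Sobolev
inequality on $\Z^d$ and H\"older's inequality give
\[
\|\zeta v\|^2_{\ell^{s^*}}\le C\|\nabla(\zeta v)\|^2_{\ell^s}
\le C(Kr^d)^{1/(2d)}\EE(\zeta v).
\]
On $A_{j+1}$ we have $\zeta v\ge\eps_02^{-j-1}$. The powers of $r$ cancel, and
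\[
a_{j+1}^{1-3/(2d)}\le C\,16^jK^{1/d}a_j^{1-1/(2d)} .
\]
This recursion is superlinear. It forces $a_j\to0$ if $a_0\le c_0K^{-\kappa}$,
for suitable $c_0$ and $\kappa$.
\end{proof}

Let $R\ge8$ be a power of $2$, and put $S=S_0(R/2)$ and $K=K(0,R)$. By the strong
Markov property, $S_0(R)$ is attained at a point $y$ with $\|y\|=R$. Consider
$u=g(0,\cdot)/S-\eps_0$ around $y$, with $r=R/8$. It is harmonic and at most $1$
on $\La_{2r+1}(y)$, and $K(y,r)\le8^dK$. If the last hypothesis of
Lemma~\ref{l:dg} holds, then $S_0(R)\le2^{-d}S$. Otherwise
\begin{equation}\label{many}
\sum_{z\in\La_{2R}}g(0,z)\wedge S\ge C^{-1}K^{-\kappa}R^dS .
\end{equation}

Let $\theta$ be the current to infinity, for unit conductances, with a unit source
at each point of $\La_{2R}$. Then $\sum\theta_e^2\le CR^{d+2}$. So the variable
$A=R^{-d-2}\sum\theta_e^2/c_e$ satisfies $\|A\|_q\le C\|1/c\|_q$. For finite $V$,
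the function $v=g_V(0,\cdot)\wedge S$ satisfies
$\EE(v)\le\EE(g_V(0,\cdot),v)\le S$. Summation by parts and the Cauchy--Schwarz
inequality give $\sum_{\La_{2R}}v\le(R^{d+2}AS)^{1/2}$. Letting $V\uparrow\Z^d$,
we see that \eqref{many} implies $S\le CK^{2\kappa}AR^{2-d}$.

In both cases, therefore,
\[
S_0(R)\le2^{-d}S_0(R/2)+CK^{2\kappa}A\,R^{2-d}.
\]
For $p$ large, $K^{2\kappa}A$ is bounded in $L^{64}$. Also
$S_0(r)\le g(0,0)$, which belongs to $L^{64}$ by Thomson's principle. Induction
on $R$ and stationarity give i).\qed

\subsection{Proof of Proposition \ref{p:green} ii)}

\begin{lemma}\label{l:osc}
For every $M$ there is $\vartheta>0$ with the following property. If
$K(x,r)\le M$ and $u$ is harmonic on $\La_{8r}(x)$, then
\[
\osc_{\La_r(x)}u\le(1-\vartheta)\osc_{\La_{9r}(x)}u .
\]
\end{lemma}

\begin{proof}
We may assume that $0\le u\le1$ on $\La_{9r}(x)$, and that $u\ge1/2$ on at least
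half of $\La_{2r}(x)$. Let $v=u+\iota$, with $0<\iota<1/4$. Choose $\zeta$ equal
to $1$ on $\La_{2r}(x)$ and to $0$ outside $\La_{4r}(x)$, with
$|\nabla\zeta|\le1/r$. The equation $\EE(v,\zeta^2/v)=0$ reads
\[
\sum_{\{y,z\}}c_{yz}\frac{(\zeta_yv_z-\zeta_zv_y)^2}{v_yv_z}=\EE(\zeta)
\le CMr^{d-2}.
\]
Since $(v_y-v_z)^2/(v_yv_z)\ge(\log v_y-\log v_z)^2$, the Cauchy--Schwarz
inequality gives $\sum_{e\subset\La_{2r}(x)}|\nabla_e\log v|\le CMr^{d-1}$.

The function $(\log\frac1{2v})_+$ vanishes on half of $\La_{2r}(x)$. By the
$\ell^1$ Poincar\'e inequality, its sum over that box is at most $CMr^d$. Hence
$u<\iota$ at no more than $CMr^d/\log\frac1{4\iota}$ points of the box. For
$\iota$ small in terms of $M$, Lemma~\ref{l:dg} applies to $1-u/\iota$. It gives
$u\ge\iota/2$ on $\La_r(x)$.
\end{proof}

We use the invariance principle of Andres, Deuschel and Slowik \cite{ads}. It
applies to stationary ergodic conductances with $\E(c^k+c^{-k})<\infty$ for some
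$k>d$. It states that, for almost every $c$, the walk with rates $c$ started at
$0$ converges under diffusive scaling to a Brownian motion with a deterministic
nondegenerate covariance. By symmetry, this covariance is $2\sigma I$ for some
$\sigma>0$.

By i), it suffices to prove ii) in probability, along sequences with
$x_L/L\to u\in\OO$ and $y_L/L\to u'\in\OO\setminus\{u\}$. We first show that, for
$\chi$ continuous with compact support in $\OO$,
\begin{equation}\label{weak}
L^{-2}\sum_zg_{U_L}(x_L,z)\chi(z/L)\longrightarrow
\sigma^{-1}\int\GG_\OO(u,z)\chi(z)\,dz\quad\text{in probability.}
\end{equation}
The left side is the quenched mean of the time integral of $\chi$ along the
rescaled walk, up to its exit from $\OO$. We truncate this integral in space and
in time.

If $\OO=\R^d$, stop the walk when it leaves $\La_{NL}$. By i) and the strong
Markov property, the annealed error is at most $CN^{2-d}$ for large $N$. Next,
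stop the rescaled walk at time $T$. The full integral of $|\chi|$ has annealed
second moment at most
\[
CL^{-4}\sum_{z,z'\in L\operatorname{supp}\chi}\E\big(g(x_L,z)g(z,z')\big)\le C .
\]
So the second error is at most $C$ times the square root of the annealed
probability that the walk is still in the cube at time $T$. By the invariance
principle, this tends to $0$ as $L\to\infty$ and then $T\to\infty$. The truncated
integral is a bounded functional of the path, almost surely continuous at Brownian
paths. After translating $x_L$ to the origin, which does not change the law of
$c$, the invariance principle gives \eqref{weak}.

Now choose $\rho>0$ so that, for large $L$, the box $\La_{\rho L}(y_L)$ lies in
$U_L$ and at distance at least $\rho L$ from $x_L$. On this box
$g_{U_L}(x_L,\cdot)$ is harmonic and bounded by $S_{x_L}(\rho L)$. Put
$r_i=9^{-i}\rho L$ for $1\le i\le k$. By Markov's inequality, with probability at
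least $1-C/M$ we have $K(y_L,r_i)\le M$ for at least half of these $i$. On that
event, Lemma~\ref{l:osc} gives
\[
\osc_{\La_{r_k}(y_L)}g_{U_L}(x_L,\cdot)\le(1-\vartheta)^{k/2}S_{x_L}(\rho L).
\]
Take $M$ large and then $k$ large. By i), this oscillation is then an arbitrarily
small multiple of $L^{2-d}$, with probability arbitrarily close to one. We
conclude by applying \eqref{weak} to a function $\chi\ge0$ of integral one,
supported close enough to $u'$.\qed

\subsection{Proof of Theorem \ref{t:main} i)}

Write $\psi^{(\ell)}_x=\psi_x^{\La_\ell(x)}$. Let $V\supset\La_\ell(x)$ be finite
or equal to $\Z^d$. By \eqref{doob} and the strong Markov property,
\[
0\le G^V(x,x)-G^{\La_\ell(x)}(x,x)\le\psi_x^2S_x(\ell).
\]
Proposition~\ref{p:green} i) and \eqref{bdg} therefore give
\begin{equation}\label{incr}
\|\psi^V_x-\psi^{(\ell)}_x\|_{64}\le C\ell^{1-d/2}.
\end{equation}
Since separated boxes are independent, it follows that
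$\Cov(\psi_0,\psi_x)\to0$ as $|x|\to\infty$.

Put $Z_x=\psi^V_x/\psi^{(\ell)}_x-1$ and $N_x=\log(1+Z_x)-Z_x$. We have
$|N_x|\le Z_x^2(1+\psi_x^{(\ell)}/\psi_x^V)$, so that
\begin{equation}\label{ZN}
\|Z_x\|_{32}\le C\ell^{1-d/2},\qquad\|N_x\|_4\le C\ell^{2-d}.
\end{equation}
Fix $\alpha,\alpha'\in\R$, and set
\[
F(v)=\alpha\log v+\alpha'v,\qquad f_x=\alpha+\alpha'\psi_x .
\]

\begin{lemma}\label{l:cov}
Fix $\eps\in(0,1/4]$ and let $\ell=\lfloor\eps\|x-y\|\rfloor$. As
$|x-y|\to\infty$, uniformly over $V\supset\La_\ell(x)\cup\La_\ell(y)$,
\[
\Cov\big(F(\psi^V_x),F(\psi^V_y)\big)
=\E\big(f_xf_y\,g_V(x,y)\big)+o(|x-y|^{2-d}).
\]
\end{lemma}

\begin{proof}
We split $F(\psi^V_x)$ into a local part, a martingale increment and a remainder:
\[
F(\psi^V_x)=F(\psi^{(\ell)}_x)+J_x+\alpha N_x,\qquad
J_x=\Big(\frac{\alpha}{\psi^{(\ell)}_x}+\alpha'\Big)(\psi^V_x-\psi_x^{(\ell)}).
\]
We do the same at $y$. The two boxes are separated, so the local parts are
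independent. For $U=\La_\ell(x)\cup\La_\ell(y)$ we have
$\psi^U_x=\psi_x^{(\ell)}$, $\psi^U_y=\psi_y^{(\ell)}$ and $G^U(x,y)=0$. By
\eqref{bdg}, $J_x$ and $J_y$ have conditional mean zero given $\F_U$. They are
therefore uncorrelated with both local parts.

Polarizing the last identity in \eqref{bdg} and using \eqref{doob}, we find
\[
\E(J_xJ_y)=\E\Big(\Big(\frac{\alpha\psi_x}{\psi^{(\ell)}_x}+\alpha'\psi_x\Big)
\Big(\frac{\alpha\psi_y}{\psi^{(\ell)}_y}+\alpha'\psi_y\Big)g_V(x,y)\Big).
\]
By \eqref{ZN} for $\Z^d$ and Proposition~\ref{p:green} i), this equals
$\E(f_xf_yg_V(x,y))+o(\ell^{2-d})$. By \eqref{ZN} again, the covariances of a
remainder with an increment or with the other remainder are
$O(\ell^{3(2-d)/2})$.

It remains to prove that $\Cov(F(\psi^{(\ell)}_x),N_y)=o(\ell^{2-d})$; the term
with $x$ and $y$ exchanged is treated in the same way. Fix $r\ge1$. By
\eqref{incr} and \eqref{ZN}, replacing $\psi_x^{(\ell)}$ by $\psi_x^{(r)}$ changes
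this covariance by at most $Cr^{1-d/2}\ell^{2-d}$. Let
\[
V'=\big(V\cap\La_{\|x-y\|^2}(y)\big)\setminus\La_{r+1}(x).
\]
This set contains $\La_\ell(y)$ when $|x-y|$ is large. Define $Z'_y$ and $N'_y$
with $V'$ in place of $V$. Since $V'$ and $\La_r(x)$ are separated, $N'_y$ is
independent of $\psi_x^{(r)}$.

The walk started at $y$ leaves $V'$ by leaving $V$, by leaving the large box, or by
entering $\La_{r+1}(x)$. It hits a given site $z$ with probability
$g(y,z)/g(z,z)\le c(z)g(y,z)$. Hence
\[
g_V(y,y)-g_{V'}(y,y)\le S_y(\|x-y\|^2)+\sum_{z\in\La_{r+1}(x)}c(z)g(y,z)^2 .
\]
The right side has $L^{16}$ norm at most $C_r\ell^{2(2-d)}$. By \eqref{bdg} and
\eqref{doob}, $\|Z_y-Z'_y\|_8\le C_r\ell^{2-d}$. Moreover,
\[
|N_y-N'_y|\le|Z_y-Z'_y|\,
\max\Big(\frac{|Z_y|}{1+Z_y},\frac{|Z'_y|}{1+Z'_y}\Big),
\]
so $\|N_y-N'_y\|_2\le C_r\ell^{3(2-d)/2}$. Altogether,
\[
\limsup\ \ell^{d-2}\big|\Cov(F(\psi^{(\ell)}_x),N_y)\big|\le Cr^{1-d/2},
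\]
and $r$ is arbitrary.
\end{proof}

Take $V=\Z^d$ in Lemma~\ref{l:cov}. By Proposition~\ref{p:green} ii),
$g(0,x)/\GG(x)\to\sigma^{-1}$ in $L^{32}$. Also
$\E(f_0f_x)\to(\alpha+\alpha')^2$. The choices $(\alpha,\alpha')=(1,0)$ and
$(0,1)$ give i).\qed

\subsection{Proof of Theorem \ref{t:main} ii)}

Let $q(\varphi)=\sigma^{-1}\E\ip{h,\varphi}^2$. We claim that
\begin{equation}\label{energy}
\sum_{x,y}\la_x\la_y\,f_xf_y\,g_{U_L}(x,y)\longrightarrow
(\alpha+\alpha')^2q(\varphi)\quad\text{in }L^1 .
\end{equation}
By Proposition~\ref{p:green} i), the pairs with $|x-y|\le2\eps L$ contribute
$O(\eps^2)$ in $L^1$. We may thus insert a continuous cutoff that vanishes for
$|x-y|\le\eps L$. Proposition~\ref{p:green} ii) then allows us to replace
$g_{U_L}(x,y)$ by $L^{2-d}\sigma^{-1}\GG_\OO(x/L,y/L)$. The resulting kernel is
continuous on $\CC\times\CC$, so it is a uniform limit of finite sums of products.
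Finally, since $\Cov(\psi_0,\psi_x)\to0$, we have
\[
L^{-d}\sum_x\chi(x/L)f_x\longrightarrow(\alpha+\alpha')\int\chi
\quad\text{in }L^2
\]
for every continuous $\chi$ with compact support. Letting $\eps\to0$ proves
\eqref{energy}.

Apply Theorem~\ref{t:bm} with $U=\emptyset$ and $V=U_L$. It gives
\[
\ip{\la,\psi^{U_L}-1}=B_{Q_L},\qquad Q_L=\ip{\la,G^{U_L}\la},
\]
where the Brownian motion $B$ depends on $L$. By \eqref{doob} and \eqref{energy}
with $(\alpha,\alpha')=(0,1)$, $Q_L$ tends to $q(\varphi)$ in probability. Hence
$B_{Q_L}-B_{q(\varphi)}\to0$ in probability. This proves the convergence in law
for $e^t$.

Now take $(\alpha,\alpha')=(1,-1)$. Choose $\eps$ so small that the boxes of
Lemma~\ref{l:cov} lie in $U_L$ for all $x,y\in L\CC$. The sum
$\sum|\la_x\la_y|(1+|x-y|)^{2-d}$ is bounded, and the pairs at bounded distance
contribute $O(L^{-2})$ to it. Lemma~\ref{l:cov} and \eqref{energy} therefore give
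\[
\operatorname{Var}\ip{\la,t^{U_L}-\psi^{U_L}}
=\E\sum_{x,y}\la_x\la_yf_xf_y\,g_{U_L}(x,y)+o(1)\longrightarrow0 .
\]

It remains to compare the means. We have $\E\psi_x^{U_L}=1$. For $x\in L\CC$ and
$\ell=\lfloor\eps L\rfloor$, with $\eps$ small, \eqref{bdg} gives
$\E t^V_x=\E\log\psi^{(\ell)}_x+\E N_x$, both for $V=U_L$ and for $V=\Z^d$. By
\eqref{ZN}, $|\E t_x^{U_L}-\E t_0|\le CL^{2-d}$. Since
$\sum|\la_x|\le CL^{(d-2)/2}$ and $d\ge3$, this difference contributes $o(1)$.
\qed

\section{Back to the Coppersmith--Diaconis weights}\label{s:errw}

Take Gamma$(a,1)$ weights, and let first $\OO=(-1,1)^d$. By \cite{st}, ERRW on the
wired box $U_L\cup\{\delta\}$, started at $\delta$, is a mixture of reversible
chains with conductances
\begin{equation}\label{xbox}
x_{yz}=W_{yz}\exp\big(t^{U_L}_y+t^{U_L}_z\big).
\end{equation}
Up to a global factor, their law is the Coppersmith--Diaconis measure
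\cite[Section 5]{st}.

Now let $\OO=\R^d$, and let $\gamma$ be an independent Gamma$(1/2,1)$ variable.
By \cite[Theorem 1]{sz} and \cite[Theorem 1]{st}, ERRW on $\Z^d$ started at $0$ is
a mixture of reversible chains with conductances
$W_{yz}\tilde G(0,y)\tilde G(0,z)$, where
$\tilde G=G+\psi\otimes\psi/(2\gamma)$. By \eqref{doob}, these are proportional to
\begin{equation}\label{xinf}
x_{yz}=W_{yz}e^{t_y+t_z}\big(1+2\gamma g(0,y)\big)\big(1+2\gamma g(0,z)\big).
\end{equation}

\begin{corollary}\label{c:errw}
Let $d\ge3$ and $a\ge a_0(d)$, and define $x$ by \eqref{xbox} or \eqref{xinf}. Put
$\bar m=\E\log W_e+2\E t_0$. For every unit vector $e$ of $\Z^d$ and every
$\varphi$ continuous with compact support in $\OO$,
\[
L^{-(d+2)/2}\sum_y\varphi(y/L)\big(\log x_{y,y+e}-\bar m\big)
\longrightarrow2\sigma^{-1/2}\ip{h,\varphi}\quad\text{in law.}
\]
The same holds for VRJP with constant weight $w\ge w_0(d)$.
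\end{corollary}

\begin{proof}
Condition $(M_p)$ holds by Proposition~\ref{p:mom}. The centred variables
$\log W_e$ are independent, so their contribution has variance $O(L^{-2})$. By
Proposition~\ref{p:green} i), the last two factors in \eqref{xinf} contribute at
most
\[
C\sum_y|\la_y|(1+|y|)^{2-d}\le CL^{1-d/2}
\]
in $L^1$. What remains is the centred mixing field tested against
$\varphi_L=\varphi+\varphi(\cdot-e/L)$. This function converges uniformly to
$2\varphi$, and Theorem~\ref{t:main} ii) applies.
\end{proof}

\section{The Goldstone modes of the sigma model}\label{s:susy}

Take constant weights $w$, the inverse temperature of the sigma model, and pin all
spins outside $U$. In horospherical coordinates, integrating out the fermions
leaves two real fields $(t,s)$ \cite{dsz}. The field $t$ has the law \eqref{mu}.
Given $t$, the field $s$ is centred Gaussian, and its covariance is the inverse of
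the Dirichlet Laplacian with conductances $we^{t_x+t_y}$. In our coupling, $t=t^U$
and $s=s^U$ has conditional covariance $G^U(x,y)/(\psi^U_x\psi^U_y)$.

As $U\uparrow\Z^d$, the pair converges in law to $(t,s)$, where $s=s^{\Z^d}$ has
conditional covariance $g$. The two-point function studied in \cite{dsz}, there
with a uniform pinning field in place of a pinned boundary, is that of the spin
component $\mathsf y=e^ts$. In our setting,
\[
\ip{\mathsf y_0\mathsf y_x}
=\lim_{U\uparrow\Z^d}\E\,G^U(0,x)=\E\,G(0,x).
\]

\begin{corollary}\label{c:susy}
Let $d\ge3$ and $w\ge w_0(d)$. Then
\[
\ip{\mathsf y_0\mathsf y_x}\sim\sigma^{-1}\GG(x)\qquad\text{as }|x|\to\infty .
\]
Moreover, let $\varphi,\varphi'$ be continuous with compact support in $\OO$, and
define $\la,\la'$ from them as in Theorem~\ref{t:main}. Then
\[
\Big(\ip{\la,t^{U_L}-\E t_0},\ \ip{\la',s^{U_L}}\Big)\longrightarrow
\sigma^{-1/2}\big(\ip{h,\varphi},\ip{h',\varphi'}\big)\quad\text{in law,}
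\]
where $h$ and $h'$ are independent Gaussian free fields on $\OO$.
\end{corollary}

\begin{proof}
Polarizing \eqref{bdg} with $U=\emptyset$ gives
$\E\,G(0,x)=\Cov(\psi_0,\psi_x)$. So the first assertion is
Theorem~\ref{t:main} i).

For the second, we treat the conditionally Gaussian field as in \cite{bs}. Given
$(W,\beta)$, the variable $\ip{\la',s^{U_L}}$ is centred Gaussian. By
\eqref{doob}, its variance is
\[
\sum_{x,y}\la'_x\la'_y\,\frac{\psi_x\psi_y}{\psi^{U_L}_x\psi^{U_L}_y}\,
g_{U_L}(x,y).
\]
By \eqref{incr}, the ratios $\psi_x/\psi_x^{U_L}$ tend to $1$ in $L^{32}$,
uniformly on the support of $\la'$. By Proposition~\ref{p:green} i) and
\eqref{energy} with $(\alpha,\alpha')=(1,0)$, this variance tends in $L^1$ to the
constant $q(\varphi')$. The joint characteristic function therefore factorizes in
the limit, and Theorem~\ref{t:main} ii) identifies the first factor.
\end{proof}

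\end{document}
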